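\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\rs}{\mathrel{|\!|}}
\newcommand{\step}[1]{\par\smallskip\noindent\textit{#1}\quad}
\title{Axioms for R\'enyi relative entropies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a divergence on the normal states of arbitrary von Neumann
algebras which is monotone, tensor additive, and separately lower
semicontinuous. We prove that it is bounded by a multiple of the
symmetrized Araki relative entropy if and only if it is an integral of
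$\alpha$-$z$ R\'enyi divergences of orders $0\leq\alpha\leq1$. The
representing measure is unique. An equivalent hypothesis is a weak
continuity condition on one family of qubit states. In particular, we
determine all divergences with these three properties that lie below
Araki relative entropy. The proof rests on an exact conversion theorem
for tensor powers, in which the only auxiliary system is one qubit in
either of two arbitrarily close pure states.
\end{abstract}

\section*{Introduction}
For probability vectors $p,q$, the R\'enyi divergences
\[
 D_\alpha(p\rs q)=\frac1{\alpha-1}\log\sum_ip_i^\alpha q_i^{1-\alpha}
\]
share two properties with their limit at $\alpha=1$, the
Kullback--Leibler entropy. They decrease under stochastic maps, and they
add on products. Mu--Pomatto--Strack--Tamuz \cite{MPST} proved a
converse. On pairs with bounded log-likelihood ratio, every finite
divergence with these two properties is an integral of R\'enyi
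divergences in the two orders of the arguments.

In quantum theory a given order $\alpha$ has many extensions. The Petz,
sandwiched and log-Euclidean divergences belong to the $\alpha$-$z$
family of Jak\v si\'c--Ogata--Pautrat--Pillet \cite{JOPP} and
Audenaert--Datta \cite{AD}. Zhang \cite{Zhang} determined its range of
monotonicity. Kato--Ueda \cite{KU}, Kato \cite{Kato} and
Hiai--Jen\v cov\'a \cite{HJ} developed it on von Neumann algebras.
Operator geometric means give further examples \cite{MBV}.

The known characterizations add an axiom strong enough to leave a single
solution. For matrices, Matsumoto \cite{Matsumoto} uses asymptotic lower
semicontinuity, Wilming--Gallego--Eisert \cite{WGE} use superadditivity,
and Gour \cite{Gour} uses monotonicity for binary guessing games.
Longo \cite{Longo} proves that monotonicity, additivity, superadditivity
and lower semicontinuity characterize the multiples of Araki relative
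entropy $S$ on arbitrary von Neumann algebras.

The question here is which divergences remain when superadditivity is
dropped. Two results on matrices are closest to it.
Verhagen--Tomamichel--Haapasalo \cite{VTH} show that the $\alpha$-$z$
divergences with $\alpha<1$ govern the large-sample order on direct sums
of pairs of pure states. Haapasalo \cite{Haapasalo} represents every
monotone additive divergence as an integral over an abstract spectrum,
whose points are not identified there.

In this paper we give an explicit answer for all divergences satisfying
\[
 D(\varphi\rs\psi)\leq c\,\bigl(S(\varphi\rs\psi)+S(\psi\rs\varphi)\bigr)
\]
with some finite $c$. They correspond bijectively to the finite positive
measures on a closed disc, whose points are the $\alpha$-$z$ divergences
and the two relative entropies. There is no injectivity or faithfulness
assumption, and no formula is prescribed on commutative algebras. The
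solutions in Longo's theorem are the masses at one boundary point.
Divergences that violate the bound, such as the geometric ones or those
of order $\alpha>1$, are not classified here.

The main step is an exact conversion theorem with one auxiliary qubit.
Its two states may be arbitrarily close, and this is what lets us reach
$S$ and the log-Euclidean divergences, which are infinite on distinct
pure states. The construction uses the approximate commutativity of
averaged observables, familiar from statistical mechanics (see
\cite{Ogata}), together with the Gram matrix method for transforming
pure states \cite{CJW}. The passage from a conversion theorem to an
integral representation follows \cite{MPST}.

Section~1 states the results and Section~2 reduces the problem to finite
algebras. Section~3 proves the conversion theorem, Section~4 proves the
classification, and Section~5 draws consequences.

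\section{Setting, axioms, and plan of the proof}

\subsection{Pairs of states}
A \emph{pair} $X=(\varphi,\psi)$ consists of two normal states of a von
Neumann algebra $M$. If $Y=(\varphi',\psi')$ is a pair on $N$, we write
$X\succeq Y$ when a normal unital completely positive (UCP) map
$\Phi:N\to M$ satisfies $\varphi\circ\Phi=\varphi'$ and
$\psi\circ\Phi=\psi'$. Pairs are \emph{equivalent} if the relation holds
in both directions. Tensor products are taken componentwise, and $X^n$,
$\varphi^n$ denote tensor powers. Put
\[
 d(X)=\inf\{r\geq0:\ e^{-r}\psi\leq\varphi\leq e^r\psi\}.
\]
The pair is \emph{comparable} if $d(X)<\infty$. It is \emph{tracial} if
$M$ has a faithful normal tracial state $\tau$ for which $\varphi,\psi$
have densities $A,B\in M$ that are invertible in $M$. Every pair of
faithful states of a finite-dimensional algebra is tracial.

A \emph{divergence} assigns to every pair a value
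$D(X)=D(\varphi\rs\psi)\in[0,+\infty]$. We retain three of the four
axioms of \cite{Longo}.
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item \textbf{Monotonicity.} If $X\succeq Y$, then $D(X)\geq D(Y)$.
\item \textbf{Tensor additivity.} $D(X\otimes Y)=D(X)+D(Y)$.
\item \textbf{Separate lower semicontinuity.} On each algebra, $D$ is
norm lower semicontinuous in each of its two arguments.
\end{enumerate}
Araki relative entropy satisfies them \cite{Araki,OP}. We write
$J(X)=S(\varphi\rs\psi)+S(\psi\rs\varphi)$.

For $0<\kappa<1$, choose unit vectors $\zeta_0,\zeta_1\in\C^2$ with
$\langle\zeta_1,\zeta_0\rangle=\kappa$, and let $\chi_0,\chi_1$ be their
vector states on $M_2$. For $0<\varepsilon<\frac12$ put
\[
 W_\kappa=(\chi_0,\chi_1),\qquad
 W_{\kappa,\varepsilon}=
 \bigl((1-\varepsilon)\chi_0+\varepsilon\chi_1,\
       \varepsilon\chi_0+(1-\varepsilon)\chi_1\bigr).
\]
The second pair is tracial. It satisfies
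$d(W_{\kappa,\varepsilon})\leq\log(1/\varepsilon)$, and its states are at
norm distance at most $2\sqrt{1-\kappa^2}$.

\subsection{The entropies that occur}
Throughout, $\beta=1-\alpha$ and
\[
 \Omega=\{(\alpha,z):\ 0<\alpha<1,\ \max(\alpha,\beta)\leq z<\infty\}.
\]
For $(\alpha,z)\in\Omega$ define, using Haagerup $L^p$ spaces,
\[
 Q_{\alpha,z}(X)=\bigl\|h_\psi^{\beta/2z}h_\varphi^{\alpha/2z}\bigr\|_{2z}^{2z}.
\]
For a tracial pair this is the same expression in $A,B$ and the norm of
$L^{2z}(M,\tau)$. We use the following known facts
\cite[Theorem~1]{Kato}, \cite{KU,HJ}. The quantity $Q_{\alpha,z}$ lies in
$[0,1]$, is jointly norm continuous, and does not decrease under normal
UCP maps. It is multiplicative on tensor products, additive on direct
sums of positive functionals, and nonincreasing in $z$. Set
$Q_{\alpha,\infty}=\lim_{z\to\infty}Q_{\alpha,z}$ and
\[
 R_{\alpha,z}=-\frac{\log Q_{\alpha,z}}{\alpha\beta},\qquad
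 R_{1,z}(X)=S(\varphi\rs\psi),\qquad R_{0,z}(X)=S(\psi\rs\varphi).
\]
Let $K$ be the compact space obtained from
\[
 \{(\alpha,1/z):\ 0\leq\alpha\leq1,\ \max(\alpha,\beta)\leq z\leq\infty\}
\]
by collapsing each of the edges $\alpha=0$ and $\alpha=1$ to a point. We
call these two points the \emph{ends} of $K$. Each $\theta\in K$ gives a
divergence $R_\theta$ satisfying (A1)--(A3). For $z=\infty$ this follows
by taking an increasing limit.

\begin{theorem}[Classification]\label{thm:main}
Let $D$ be a divergence on all von Neumann algebras satisfying
\textup{(A1)--(A3)}. The following conditions are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item \textbf{Sublinear growth on close pairs.}
If $X_n=(\varphi_n,\psi_n)$ are pairs with $\|\varphi_n-\psi_n\|\to0$ and
$d(X_n)\leq r_n\to\infty$, then $D(X_n)/r_n\to0$.
\item \textbf{The qubit condition.}
\[
 \lim_{\kappa\uparrow1}\ \limsup_{\varepsilon\downarrow0}\
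 \frac{D(W_{\kappa,\varepsilon})}{\log(1/\varepsilon)}=0.
\]
\item \textbf{Domination by relative entropy.}
$D\leq cJ$ for a finite constant $c$.
\item \textbf{Integral representation.}
There is a finite positive Borel measure $\mu$ on $K$ such that, for every
pair on every von Neumann algebra,
\begin{equation}\label{eq:rep}
 D(\varphi\rs\psi)=\int_KR_\theta(\varphi\rs\psi)\,d\mu(\theta).
\end{equation}
\end{enumerate}
The measure $\mu$ is unique, and is determined by the values of $D$ on
faithful states of matrix algebras. Conversely, \eqref{eq:rep} defines a
divergence satisfying \textup{(A1)--(A3)} for every finite positive $\mu$.
\end{theorem}

The proof depends on the following statement, in which $D$ does not
appear.

\begin{theorem}[Exact conversion with one qubit]\label{thm:conv}
Let $X,Y$ be tracial pairs. If $R_\theta(X)>R_\theta(Y)$ for all
$\theta\in K$, then, for every $0<\kappa<1$,
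\[
 X^n\otimes W_\kappa\succeq Y^n\qquad\text{for all sufficiently large }n.
\]
Conversely, if this relation holds for one $\kappa$ and infinitely many
$n$, then $R_\theta(X)\geq R_\theta(Y)$ for all $\theta\in K$.
\end{theorem}

\begin{remark}[What the hypothesis excludes]
Condition (ii) is not automatic, even at order $1/2$. The geometric
divergence $-\log\operatorname{Tr}(\rho\#\sigma)$ of density matrices is
monotone and additive. The formula for the geometric mean of $2\times2$
matrices gives
$\operatorname{Tr}(\rho\#\sigma)=2\sqrt{\varepsilon(1-\varepsilon)}$ on
$W_{\kappa,\varepsilon}$. The limit in (ii) is therefore $1/2$.
\end{remark}

\subsection{How the proof is organized}
The auxiliary qubit allows us to build a UCP map from any suitable
decomposition $\kappa1=\sum_jf_jw_j^*v_j$. We construct one on
$M^{\otimes n}$ from spectral windows of the two densities. Each term has
three exponents: its probabilities under the two states, and the overlap
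$f_j$. The $\alpha$-$z$ divergences of $X$ confine these exponents to a
convex region. Those of $Y$ describe which exponents can be realized by
states on the target algebra. Comparing the two regions proves
Theorem~\ref{thm:conv}.

The conversion survives exponentially small noise on the qubit, at the
price of a second such qubit. Under (ii) these qubits have negligible cost
per copy. Hence $D$ is an increasing additive functional of the function
$\theta\mapsto R_\theta(X)$, and the Riesz theorem gives $\mu$.

\section{Tracial pairs and elementary consequences}

We write $R(X)$ for the function $\theta\mapsto R_\theta(X)$. For a
tracial pair put
\[
 h_X(\alpha,z)=\alpha\beta R_{\alpha,z}(X).
\]
This equals $-\log Q_{\alpha,z}(X)$ for $0<\alpha<1$ and vanishes at the
ends.

\begin{lemma}[The function $R(X)$]\label{lem:tracial}
Let $X$ be tracial. Then $R(X)$ is continuous on $K$, and is strictly
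positive if $\varphi\ne\psi$. Moreover
\begin{gather}
 h_X(\alpha,\infty)=-\log\tau\bigl(e^{\alpha\log A+\beta\log B}\bigr),
 \label{eq:LE}\\
 \alpha R_{\alpha,z}(X)\leq S(\varphi\rs\psi),\qquad
 R_\theta(X)\leq J(X)\leq d(X)\,\|\varphi-\psi\|.\label{eq:bounds}
\end{gather}
\end{lemma}
\begin{proof}
For real $\alpha,s$, the operator
$G=B^{\beta s/2}A^{\alpha s}B^{\beta s/2}$ is positive and invertible. It
is real analytic in $(\alpha,s)$ and equals $1$ at $s=0$. So
$s^{-1}\log G$ is real analytic, with value $\alpha\log A+\beta\log B$ at
$s=0$. Thus $Q=\tau(\exp(s^{-1}\log G))$ is real analytic. It equals
$Q_{\alpha,z}(X)$ at $s=1/z$, which gives \eqref{eq:LE}.

At $\alpha=0,1$ we have $Q=1$. Differentiation under the trace gives, for
every $s$,
\[
 \partial_\alpha Q|_{\alpha=1}=\tau(A(\log A-\log B))=S(\varphi\rs\psi),
 \qquad \partial_\alpha Q|_{\alpha=0}=-S(\psi\rs\varphi).
\]
This proves continuity on $K$. If $\varphi\ne\psi$, a two-outcome
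measurement gives distinct probability vectors, and monotonicity gives
strict positivity.

The function \eqref{eq:LE} is concave in $\alpha$, so it lies below its
tangents at $0$ and $1$. Since
$h_X(\alpha,z)\leq h_X(\alpha,\infty)$, we obtain
$\alpha R_{\alpha,z}\leq S(\varphi\rs\psi)$ and
$\beta R_{\alpha,z}\leq S(\psi\rs\varphi)$. Their sum is
$R_\theta\leq J$. Finally $J(X)=\tau((A-B)(\log A-\log B))$, and
$\|\log A-\log B\|\leq d(X)$ by operator monotonicity of the logarithm.
\end{proof}

Say that a sequence $X_k$ \emph{approximates} $X$ if $X\succeq X_k$ for all
$k$, and $E(X_k)\to E(X)$ for every divergence $E$ satisfying (A1) and
(A3).

\begin{lemma}[Reduction to tracial pairs]\label{lem:approx}
Every pair is approximated by pairs satisfying an order bound
$\varphi\leq C\psi$. Each of these is approximated by comparable pairs,
and each comparable pair is approximated by tracial pairs.
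\end{lemma}
\begin{proof}
The UCP map $x\mapsto(1-t)x+t\varphi(x)1$ sends $X$ to
$(\varphi,(1-t)\psi+t\varphi)$. Axioms (A1) and (A3) show that these pairs
approximate $X$ as $t=1/k\to0$. Exchanging the roles of the two states
gives the second assertion.

Let $X$ be comparable. It is equivalent to its compression to the common
support of the two states, so we may assume that $\psi$ is faithful. We
use Haagerup's reduction theorem \cite[Theorem~2.1 and its proof]{HJX}. It
provides an algebra $\widehat M\supset M$, a faithful normal conditional
expectation $\mathcal E:\widehat M\to M$, and increasing subalgebras
$\widehat M_k$ with weakly dense union. Each $\widehat M_k$ is the range
of a normal conditional expectation $\mathcal E_k$ preserving
$\widehat\psi=\psi\circ\mathcal E$. On $\widehat M_k$, the state
$\widehat\psi$ has a bounded invertible density with respect to a
faithful normal tracial state.

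Put $\widehat\varphi=\varphi\circ\mathcal E$. The restriction $X_k$ of
$(\widehat\varphi,\widehat\psi)$ to $\widehat M_k$ is comparable, hence
tracial, and $X\succeq X_k$. The pair $X$ is equivalent to
$(\widehat\varphi,\widehat\psi)$, and $X_k$ is equivalent to
$(\widehat\varphi\circ\mathcal E_k,\widehat\psi)$. The functionals
$\widehat\psi(y\,\cdot\,)$ with $y\in\bigcup_k\widehat M_k$ are dense in
$\widehat M_*$, and each is eventually fixed by $\mathcal E_k$. Hence
$\widehat\varphi\circ\mathcal E_k\to\widehat\varphi$ in norm, and (A3)
applies.
\end{proof}

It follows that $R(X)$ is a Borel function for every pair. The first two
inequalities in \eqref{eq:bounds} extend to all pairs. The last extends to
comparable pairs, since $d$ and the norm distance are monotone.

\section{The asymptotic step}

The root fidelity $F(\rho,\sigma)$ of two normal states is the supremum of
$|\langle\xi,\eta\rangle|$ over vectors implementing them in a common
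normal representation. It equals $Q_{1/2,1/2}$. We use its
multiplicativity on tensor products and the standard inequalities
\begin{equation}\label{eq:fid}
 F(\rho,\sigma)\geq1-\tfrac12\|\rho-\sigma\|,\qquad
 \rho\leq c\rho'\ \Longrightarrow\ F(\rho,\sigma)\leq\sqrt c\,F(\rho',\sigma).
\end{equation}
If $0\leq f<F(\rho,\sigma)$, there are implementing vectors with inner
product exactly $f$. Indeed, one tensors vectors of larger overlap with
suitable unit vectors of $\C^2$.

\subsection*{UCP maps from decompositions of the identity}

\begin{lemma}[Construction of the map]\label{lem:map}
Let $X=(\varphi,\psi)$ and $Y=(\varphi',\psi')$ be pairs on $M$ and $N$.
For $j$ in a finite set, let $v_j,w_j\in M$, let $\rho_j,\sigma_j$ be
normal states of $N$, and let $0\leq f_j<F(\rho_j,\sigma_j)$. Suppose that
\begin{gather*}
 \sum_jv_j^*v_j\leq1,\qquad\sum_jw_j^*w_j\leq1,\qquad
 \sum_jf_jw_j^*v_j=\kappa1,\\
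 \sum_j\varphi(v_j^*v_j)\rho_j\leq\varphi',\qquad
 \sum_j\psi(w_j^*w_j)\sigma_j\leq\psi'.
\end{gather*}
Then $X\otimes W_\kappa\succeq Y$.
\end{lemma}
\begin{proof}
Adjoin one term with $v=(1-\sum v_j^*v_j)^{1/2}$, $w=0$ and $f=0$. Choose
its state $\rho=\sigma$ so that
$\varphi(v^*v)\rho=\varphi'-\sum\varphi(v_j^*v_j)\rho_j$. This is possible
because the right side is positive and has mass $\varphi(v^*v)$. Adjoin a
second term symmetrically. All four inequalities are now equalities.

Choose normal representations $\pi_j$ of $N$ and vectors $\xi_j,\eta_j$
implementing $\rho_j,\sigma_j$, with $\langle\eta_j,\xi_j\rangle=f_j$. Let
$M$ act on $\mathcal H$. As $\zeta_0,\zeta_1$ is a basis of $\C^2$, the
formulas
\[
 V(h\otimes\zeta_0)=\bigoplus_j\xi_j\otimes v_jh,\qquad
 V(h\otimes\zeta_1)=\bigoplus_j\eta_j\otimes w_jh
\]
define an operator on $\mathcal H\otimes\C^2$. The three operator
identities say exactly that $V$ is an isometry. The normal UCP map
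$\Phi(y)=V^*\bigl(\bigoplus_j\pi_j(y)\otimes1\bigr)V$ has range commuting
with $M'\otimes1$, so it takes values in $M\otimes M_2$. Finally
\[
 (\varphi\otimes\chi_0)\circ\Phi=\sum_j\varphi(v_j^*v_j)\rho_j=\varphi',
\]
and likewise $(\psi\otimes\chi_1)\circ\Phi=\psi'$.
\end{proof}

\subsection*{Decomposition on the source algebra}
Fix a tracial pair $X$ and put $C=1+\max_KR(X)$. For $\varepsilon\geq0$
consider the compact set
\[
 \mathcal C_\varepsilon=\bigl\{(a,b,c)\in[0,C]^3:\
 \alpha a+\beta b+2zc\geq h_X(\alpha,z)-\varepsilon
 \text{ for all }(\alpha,z)\in\Omega\bigr\}.
\]

\begin{lemma}[Decomposition of the identity]\label{lem:source}
Fix $0<\kappa<1$ and $\varepsilon>0$, and put
$\lambda_0=(1+\sqrt\kappa)/2<1$. There is a constant $\Gamma$ with the
following property. For all large $n$ there are $O(n)$ terms, each
consisting of $v_j,w_j\in M^{\otimes n}$, a number $f_j>0$ and a point
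$(a_j,b_j,c_j)\in\mathcal C_\varepsilon$, such that
\begin{gather}
 \sum_jv_j^*v_j\leq\lambda_0,\qquad\sum_jw_j^*w_j\leq\lambda_0,\qquad
 \sum_jf_jw_j^*v_j=\kappa1,\label{eq:dec}\\
 \varphi^n(v_j^*v_j)\leq e^{-na_j},\qquad
 \psi^n(w_j^*w_j)\leq e^{-nb_j},\qquad
 f_j\leq\min\{\sqrt\kappa,\ \Gamma e^{-nc_j}\}.\label{eq:exp}
\end{gather}
\end{lemma}
\begin{proof}
We also write $\tau$ for the product trace, and put $A_n=A^{\otimes n}$,
$B_n=B^{\otimes n}$.

\step{Step 1: almost commuting spectral windows.}
Let $L$ bound $\|\log A\|$ and $\|\log B\|$, and set
\[
 H=\tfrac1n\log A_n,\qquad H'=\tfrac1n\log B_n.
\]
These are averages of single-site operators, so $\|H\|,\|H'\|\leq L$ and
$\|[H,H']\|\leq2L^2/n$. Choose smooth functions
$u_1,\dots,u_m:\mathbb R\to[0,1]$, independent of $n$, with
$\sum u_i^2=1$ on $[-L,L]$ and with $u_i$ supported in an interval
$[t_i-\varepsilon,t_i]$. Put
\[
 U_i=u_i(H),\quad U_k'=u_k(H'),\quad
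 P_i=1_{[t_i-\varepsilon,t_i]}(H),\quad P_k'=1_{[t_k-\varepsilon,t_k]}(H').
\]
Fourier inversion and the bound $\|[e^{isH},T]\|\leq|s|\,\|[H,T]\|$,
applied once to $H$ and once to $H'$, give $\|[U_i,U_k']\|=O(1/n)$.

Set $\gamma=(1-\sqrt\kappa)/(2m^2)$ and $\delta=\gamma/3$. For each $i,k$
define, suppressing these indices,
\[
 y=U_k'U_i,\qquad \bar y=y\,1_{(\delta,\infty)}(|y|),\qquad
 x=U_k'^{\,2}U_i^2-\bar y^2.
\]
Then
\begin{equation}\label{eq:one}
 \sum_{i,k}(\bar y^2+x)=1.
\end{equation}
We have $\|y^2-\bar y^2\|\leq2\delta$ and
$U_k'^{\,2}U_i^2-y^2=U_k'[U_k',U_i]U_i$. Hence $\|x\|\leq\gamma$ for large
$n$. Both $\bar y$ and $x$ have right support under $P_i$ and left support
under $P_k'$.

\step{Step 2: the principal terms.}
For each $i,k$ take
\[
 v=\kappa^{1/4}\bar y,\qquad w=\kappa^{1/4}\bar y^{\,*},\qquad f=\sqrt\kappa.
\]
Then $fw^*v=\kappa\bar y^2$. Since $\sum y^*y=\sum yy^*=1$, these terms
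contribute at most $\sqrt\kappa$ to each of the first two sums in
\eqref{eq:dec}. Attach to such a term the projection
$\Pi=1_{(\delta,\infty)}(|y|)$ and the number $s=\delta$.

\step{Step 3: the remaining terms.}
Let $x=o|x|$ be the polar decomposition and put
$\ell_n=\lceil nC/\log2\rceil$. For $0\leq\ell<\ell_n$, let $\Pi_\ell$ be
the spectral projection of $|x|$ for
$(\gamma2^{-\ell-1},\gamma2^{-\ell}]$. Let $\Pi_{\ell_n}$ be the one for
$(0,\gamma2^{-\ell_n}]$. For $0\leq\ell\leq\ell_n$ take
\[
 f_\ell=2^{-\ell}\sqrt\kappa,\qquad
 v_\ell=\bigl(\kappa f_\ell^{-1}|x|\Pi_\ell\bigr)^{1/2},\qquad
 w_\ell=v_\ell o^*.
\]
Then
\[
 \sum_\ell f_\ell w_\ell^*v_\ell=\kappa x,\qquad
 v_\ell^*v_\ell\leq\gamma\Pi_\ell,\qquad
 w_\ell^*w_\ell\leq\gamma\,o\Pi_\ell o^*.
\]
For fixed $i,k$ the $\Pi_\ell$ are mutually orthogonal. All these terms
together therefore contribute at most $m^2\gamma=(1-\sqrt\kappa)/2$ to each
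of the first two sums. With \eqref{eq:one}, this proves \eqref{eq:dec}.

Attach to the $\ell$th term the projection $\Pi=\Pi_\ell$. Put
$s=\gamma2^{-\ell-2}$ if $\ell<\ell_n$, and $s=0$ if $\ell=\ell_n$.

\step{Step 4: estimate the exponents.}
Fix any term, and write $p=\varphi^n(v^*v)$ and $q=\psi^n(w^*w)$. We have
$v^*v\leq\Pi\leq P_i$, while $w^*w$ lies under a subprojection of $P_k'$
equivalent to $\Pi$. Thus
\[
 p\leq e^{nt_i}\tau(\Pi),\qquad q\leq e^{nt_k}\tau(\Pi).
\]
Let $(\alpha,z)\in\Omega$, so that $2z\geq1$. From
$x=U_k'yU_i-\bar y^2$ we get $\|x\|_{2z}\leq2\|y\|_{2z}$. Consequently
every term, of either kind, satisfies
\[
 \tau(\Pi)\,s^{2z}\leq\|y\|_{2z}^{2z}.
\]
The factorization
$y=(U_k'B_n^{-\beta/2z})(B_n^{\beta/2z}A_n^{\alpha/2z})(A_n^{-\alpha/2z}U_i)$
gives
\[
 \|y\|_{2z}^{2z}\leq e^{-n(\alpha t_i+\beta t_k-\varepsilon)}Q_{\alpha,z}(X)^n.
\]
Combining these estimates,
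\begin{equation}\label{eq:pqs}
 p^\alpha q^\beta s^{2z}\leq e^{-n(h_X(\alpha,z)-\varepsilon)}.
\end{equation}

Let $a,b,c$ be the minima of $C$ with $-\frac1n\log p$, $-\frac1n\log q$,
$-\frac1n\log s$, respectively. They are nonnegative. If none equals $C$,
then \eqref{eq:pqs} shows that $(a,b,c)\in\mathcal C_\varepsilon$. If one
of them equals $C$, the same holds because
$\alpha C,\ \beta C,\ 2zC\geq h_X(\alpha,z)$. Finally, $f\leq4s/\gamma$
for every term with $s>0$, and $f\leq e^{-nC}$ for those with $s=0$. This
proves \eqref{eq:exp} with $\Gamma=4/\gamma$.
\end{proof}

\subsection*{States on the target algebra}
Fix a tracial pair $Y=(\varphi',\psi')$ on $N$, with densities $A',B'$.
Call $(a,b,c)\in[0,\infty)^3$ \emph{attained at level $n$} if there are
normal states $\rho,\sigma$ of $N^{\otimes n}$ with
\[
 \rho\leq e^{na}\varphi'^{\,n},\qquad\sigma\leq e^{nb}\psi'^{\,n},\qquad
 F(\rho,\sigma)\geq e^{-nc}.
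\]

\begin{lemma}[Attainable exponents]\label{lem:target}
Suppose that $a,b,c\geq0$ and $\alpha a+\beta b+2zc\geq h_Y(\alpha,z)$ on
$\Omega$. Then, for every $r>0$, the triple $(a+r,b+r,c+r)$ is attained at
all large levels.
\end{lemma}
\begin{proof}
\step{Step 1: a convex set.}
Let $\mathcal G$ be the closure of the set of triples attained at some
level. It is stable under increasing a coordinate, and tensor products
show that it is convex. If a triple is attained at level $n_0$, take
tensor powers of its states and fill the remaining factors, fewer than
$n_0$, with $\varphi'$ and $\psi'$. As $F(\varphi',\psi')>0$, this shows
that it suffices to prove $(a,b,c)\in\mathcal G$. By separation, we must
check that
\begin{equation}\label{eq:sep}
 \lambda_1a+\lambda_2b+2zc\geq m(\lambda_1,\lambda_2,z)
 :=\inf_{(a',b',c')\in\mathcal G}(\lambda_1a'+\lambda_2b'+2zc')
\end{equation}
for all $\lambda_1,\lambda_2,z\geq0$.

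\step{Step 2: reduce to parameters in $\Omega$.}
Replacing $\rho$ by $\varphi'^{\,n}$ and using \eqref{eq:fid}, we see that
\[
 (a',b',c')\in\mathcal G\quad\Longrightarrow\quad(0,b',c'+a'/2)\in\mathcal G.
\]
Hence $m(\lambda_1,\lambda_2,z)\leq m(z,\lambda_2,z)$ when $\lambda_1>z$,
and symmetrically in $\lambda_2$. Since $a,b\geq0$, it is enough to prove
\eqref{eq:sep} when $\lambda_1,\lambda_2\leq z$.

The points $(d(Y),0,0)$ and $(0,d(Y),0)$ belong to $\mathcal G$, so $m=0$
if $\lambda_1\lambda_2=0$. By homogeneity, it remains to prove that
$m(\alpha,\beta,z)\leq h_Y(\alpha,z)$ for $(\alpha,z)\in\Omega$.

\step{Step 3: select one spectral block.}
Fix $(\alpha,z)\in\Omega$. Let $P_i$ and $P_k'$ now be the spectral
projections of $A'^{\otimes n}$ and $B'^{\otimes n}$ for $(e^{i-1},e^i]$
and $(e^{k-1},e^k]$. Only $O(n)$ of them are nonzero, and these have
$|i|,|k|=O(n)$. By the triangle inequality in $L^{2z}$, some $y=P_k'P_i$
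satisfies
\[
 e^{\alpha i+\beta k}\|y\|_{2z}^{2z}\geq n^{-O(1)}Q_{\alpha,z}(Y)^n.
\]
In particular $\|y\|_{2z}\geq e^{-O(n)}$. So, for a suitable constant
$C'$, the spectrum of $|y|$ below $e^{-C'n}$ contributes at most half of
$\|y\|_{2z}^{2z}$. Divide the rest into $O(n)$ dyadic intervals. We obtain
a spectral projection $\Pi\leq P_i$ of $|y|$ and a number $0<s\leq1$ with
\begin{equation}\label{eq:block}
 |y|\Pi\geq s\Pi,\qquad
 e^{\alpha i+\beta k}\,t\,s^{2z}\geq n^{-O(1)}Q_{\alpha,z}(Y)^n,
 \qquad t:=\tau(\Pi).
\end{equation}

Write $y=o|y|$. The unit vectors $t^{-1/2}\Pi$ and $t^{-1/2}o\Pi$ of
$L^2(N^{\otimes n},\tau)$ implement the states $\rho,\sigma$ with densities
$\Pi/t$ and $o\Pi o^*/t$. Since $\Pi\leq P_i$ and $o\Pi o^*\leq P_k'$,
\[
 \rho\leq t^{-1}e^{1-i}\varphi'^{\,n},\qquad
 \sigma\leq t^{-1}e^{1-k}\psi'^{\,n}.
\]
The inner product of the two vectors is
\[
 t^{-1}\tau(\Pi o^*\Pi)=t^{-1}\tau(\Pi o^*P_k'P_i\Pi)
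 =t^{-1}\tau(\Pi|y|)\geq s.
\]
By \eqref{eq:block}, the triple so attained has
$\alpha a'+\beta b'+2zc'\leq h_Y(\alpha,z)+O(n^{-1}\log n)$. Let
$n\to\infty$.
\end{proof}

When $c=0$ we need fidelity close to one, which the last lemma does not
provide. It comes from the following known form of the asymptotic
equipartition property; see \cite{FGR} and \cite[Lemma~3.2]{Longo}.

\begin{proposition}[Equipartition]\label{prop:aep}
Let $\omega,\chi$ be normal states of a $\sigma$-finite algebra, with
$\omega$ bounded by a multiple of $\chi$, and let $a>S(\omega\rs\chi)$.
There are normal states $\omega_n$ with $\|\omega_n-\omega^n\|\to0$ and
$\omega_n\leq e^{na}\chi^n$ for all large $n$.
\end{proposition}

The link between this property and the log-Euclidean divergence, used in
Step~2 below, also appears in \cite{Mosonyi}.

\begin{lemma}[Target states for each exponent]\label{lem:serve}
Assume that $R(X)>R(Y)$ on $K$, and let $(a,b,c)\in\mathcal C_0$. There are
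$r>0$ and normal states $\rho_n,\sigma_n$ of $N^{\otimes n}$ such that, for
large $n$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item either $\rho_n=\varphi'^{\,n}$, or $\rho_n\leq e^{n(a-r)}\varphi'^{\,n}$;
\item either $\sigma_n=\psi'^{\,n}$, or $\sigma_n\leq e^{n(b-r)}\psi'^{\,n}$;
\item either $F(\rho_n,\sigma_n)\to1$, or $F(\rho_n,\sigma_n)\geq e^{-n(c-r)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
\step{Step 1: the case $c>0$.}
The ratio $h_Y(\alpha,z)/(\alpha a+\beta b+2zc)$ is continuous for
$0\leq\alpha\leq1$ and $\max(\alpha,\beta)\leq z<\infty$. It is less than
one on $\Omega$, vanishes at $\alpha=0,1$, and tends to zero uniformly as
$z\to\infty$. It is therefore bounded by some $\lambda<1$.

By Lemma~\ref{lem:target}, $(\lambda a+r,\lambda b+r,\lambda c+r)$ is
attained at all large levels, for every $r>0$. If $a=0$, replace $\rho_n$
by $\varphi'^{\,n}$. By \eqref{eq:fid} this increases the third exponent by
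at most $r/2$. Proceed in the same way if $b=0$. For sufficiently small
$r$, all three assertions hold.

\step{Step 2: the case $c=0$.}
Letting $z\to\infty$ gives
$\alpha a+\beta b\geq\alpha\beta R_{\alpha,\infty}(X)$ for $0<\alpha<1$.

Suppose that $a=0$. Divide by $\beta$ and let $\alpha\to1$ to obtain
$b\geq S(\varphi\rs\psi)>S(\varphi'\rs\psi')$. Take
$\rho_n=\varphi'^{\,n}$, and take $\sigma_n$ from
Proposition~\ref{prop:aep} with $\omega=\varphi'$ and $\chi=\psi'$. The
case $b=0$ is symmetric.

Now let $a,b>0$, and put $g(t)=h_Y(t,\infty)$. The function
\[
 k(t)=ta+(1-t)b-g(t)
\]
is strictly positive on $[0,1]$. Let $t$ be a point where it attains its
minimum. Then $(1-t)k'(t)\geq0$ and $tk'(t)\leq0$. By \eqref{eq:LE}, the
operator $\exp(t\log A'+(1-t)\log B'+g(t))$ is the density of a state
$\omega$. This density is bounded, so $\omega$ is bounded by multiples of
$\varphi'$ and $\psi'$. Since $g'(t)=-\omega(\log A'-\log B')$,
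\[
 S(\omega\rs\varphi')=g(t)+(1-t)g'(t),\qquad
 S(\omega\rs\psi')=g(t)-tg'(t).
\]
It follows that
\[
 a-S(\omega\rs\varphi')=k(t)+(1-t)k'(t)>0,\qquad
 b-S(\omega\rs\psi')=k(t)-tk'(t)>0.
\]
Apply Proposition~\ref{prop:aep} to $(\omega,\varphi')$ and to
$(\omega,\psi')$. The resulting states satisfy (a) and (b) for small $r$.

In each of these cases $\|\rho_n-\sigma_n\|\to0$, so
$F(\rho_n,\sigma_n)\to1$ by \eqref{eq:fid}.
\end{proof}

\subsection*{Proof of Theorem~\ref{thm:conv}}
Around each point of $\mathcal C_0$ take the open ball of radius $r/2$ in
the maximum norm, with $r$ from Lemma~\ref{lem:serve}. Finitely many of
these balls cover $\mathcal C_0$. Let $r_0$ be the least of the
corresponding numbers $r$. The compact sets $\mathcal C_\varepsilon$
decrease to $\mathcal C_0$, so the same balls cover
$\mathcal C_\varepsilon$ for some $\varepsilon>0$. Apply
Lemma~\ref{lem:source} with this $\varepsilon$.

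For each term $j$, choose a ball containing $(a_j,b_j,c_j)$. Let
$\rho_j,\sigma_j$ be the states at level $n$ attached to its centre. By
\eqref{eq:exp} and (a), either $\rho_j=\varphi'^{\,n}$ or
$\varphi^n(v_j^*v_j)\rho_j\leq e^{-nr_0/2}\varphi'^{\,n}$. Hence, for large
$n$,
\[
 \sum_j\varphi^n(v_j^*v_j)\rho_j
 \leq\bigl(\lambda_0+O(n)e^{-nr_0/2}\bigr)\varphi'^{\,n}\leq\varphi'^{\,n}.
\]
The corresponding inequality for $\psi'^{\,n}$ follows from (b).

By (c), for large $n$ either $F(\rho_j,\sigma_j)>\sqrt\kappa$, or
\[
 F(\rho_j,\sigma_j)\geq e^{nr_0/2}e^{-nc_j}>\Gamma e^{-nc_j}.
\]
In both cases $F(\rho_j,\sigma_j)>f_j$. Only finitely many sequences of
states are involved, so one threshold for $n$ serves every $j$.
Lemma~\ref{lem:map} now gives $X^n\otimes W_\kappa\succeq Y^n$.

For the converse, note that $Q_{\alpha,z}(W_\kappa)=\kappa^{2z}>0$ on
$\Omega$. Monotonicity and additivity give $R(X)\geq R(Y)$ on $\Omega$,
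after division by $n$. Continuity extends this to $K$. \qed

\section{Detailed proof of the classification}

Condition (i) implies (ii). Indeed, if (ii) fails, there are
$\kappa_n\to1$ and $\varepsilon_n\to0$ for which
$D(W_{\kappa_n,\varepsilon_n})/\log(1/\varepsilon_n)$ stays away from zero.
Condition (iv) implies (iii), and (iii) implies (i), by \eqref{eq:bounds}.
It remains to derive (iv) from (ii), and to prove uniqueness and the
converse.

\subsection{Add noise to the auxiliary qubit}
The pure pair $W_\kappa$ may have infinite divergence. We therefore replace
it by faithful pairs.

\begin{lemma}[Correction of small noise]\label{lem:noise}
Suppose that $X\otimes W_\kappa\succeq Y$ and $d(X),d(Y)\leq r$. Put
$\eta=1-\kappa$. If $0<\varepsilon\leq\eta e^{-2r}/4$, then
\[
 X\otimes W_{\kappa,\varepsilon}\otimes W_{\kappa,\varepsilon}\succeq Y.
\]
\end{lemma}
\begin{proof}
Let $\Phi$ be the given map, and let $(\varphi'',\psi'')$ be the image of
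$X\otimes W_{\kappa,\varepsilon}$ under it. Since
\[
 (\varphi\otimes\chi_1)\circ\Phi\leq e^r(\psi\otimes\chi_1)\circ\Phi
 =e^r\psi'\leq e^{2r}\varphi',
\]
we have $\varphi''\leq(1+\eta/4)\varphi'$. Likewise
$\psi''\leq(1+\eta/4)\psi'$. The functionals
\[
 \varphi^\flat=\frac{\varphi'-\kappa\varphi''}{\eta},\qquad
 \psi^\flat=\frac{\psi'-\kappa\psi''}{\eta}
\]
are thus states, with
$\frac12\varphi'\leq\varphi^\flat\leq\eta^{-1}\varphi'$ and
$\frac12\psi'\leq\psi^\flat\leq\eta^{-1}\psi'$. In particular
$\varepsilon\psi^\flat\leq\frac14\varphi'\leq(1-\varepsilon)\varphi^\flat$,
and symmetrically. Hence
\[
 \rho=\frac{(1-\varepsilon)\varphi^\flat-\varepsilon\psi^\flat}{1-2\varepsilon},
 \qquad
 \sigma=\frac{(1-\varepsilon)\psi^\flat-\varepsilon\varphi^\flat}{1-2\varepsilon}
\]
are normal states.

On the second qubit perform the usual unambiguous discrimination of
$\chi_0$ and $\chi_1$. Its effects $E_0,E_1$ are $(1+\kappa)^{-1}$ times
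the projections onto $\zeta_1^\perp,\zeta_0^\perp$, and
$E_2=1-E_0-E_1\geq0$. The outcome probabilities are $(\eta,0,\kappa)$ in
$\chi_0$ and $(0,\eta,\kappa)$ in $\chi_1$. Prepare $\rho$ on outcome $0$,
prepare $\sigma$ on outcome $1$, and apply $\Phi$ on outcome $2$. The first
output state is
\[
 \eta\bigl((1-\varepsilon)\rho+\varepsilon\sigma\bigr)+\kappa\varphi''
 =\eta\varphi^\flat+\kappa\varphi''=\varphi'.
\]
The second is $\psi'$ by the same computation.
\end{proof}

\subsection{Comparison of tracial pairs}
Assume (ii) from now on. Let $X,Y$ be tracial with $R(X)>R(Y)$ on $K$, and
put $r=\max\{d(X),d(Y)\}>0$. Apply Theorem~\ref{thm:conv}, and then
Lemma~\ref{lem:noise} to $X^n,Y^n$ with
$\varepsilon_n=(1-\kappa)e^{-2nr}/4$. For large $n$, (A1) and (A2) give
\[
 nD(Y)\leq nD(X)+2D(W_{\kappa,\varepsilon_n}).
\]
Dividing by $n$, we obtain
\[
 D(Y)\leq D(X)+4r\limsup_{\varepsilon\downarrow0}
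 \frac{D(W_{\kappa,\varepsilon})}{\log(1/\varepsilon)}.
\]
Let $\kappa\uparrow1$ to conclude that $D(Y)\leq D(X)$.

By (ii), some $Z=W_{\kappa,\varepsilon}$ has $D(Z)<\infty$, and
$\min_KR(Z)>0$ by Lemma~\ref{lem:tracial}. Every tracial $Y$ satisfies
$R(Y)<R(Z^m)$ for some $m$. Thus $D$ is finite on tracial pairs.

If only $R(X)\geq R(Y)$, then $R(X^m\otimes Z)>R(Y^m)$, so
$mD(X)+D(Z)\geq mD(Y)$ for every $m$. We have proved, for tracial pairs,
\begin{equation}\label{eq:compare}
 R(X)\geq R(Y)\text{ on }K\quad\Longrightarrow\quad D(X)\geq D(Y).
\end{equation}

\subsection{Construct the measure}
Let $\mathcal V\subset C(K,\mathbb R)$ be the rational vector space of the
functions $(R(X)-R(Y))/m$, with $X,Y$ tracial and $m\geq1$ an integer. Set
\[
 \Lambda\Bigl(\frac{R(X)-R(Y)}m\Bigr)=\frac{D(X)-D(Y)}m.
\]
An inequality between two elements of $\mathcal V$ can be rewritten as an
inequality between the functions $R$ of two tensor products. So (A2) and
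\eqref{eq:compare} show that $\Lambda$ is well defined, rationally linear,
and order preserving.

As $R(Z)\in\mathcal V$ is strictly positive, the functional
\[
 p(f)=\inf\{\Lambda(g):g\in\mathcal V,\ g\geq f\},\qquad f\in C(K,\mathbb R),
\]
is finite and Lipschitz. It is subadditive and homogeneous for positive
rational scalars, hence sublinear. The Hahn--Banach theorem gives a linear
functional $\ell\leq p$. It is positive because $p(f)\leq0$ for $f\leq0$.
It extends $\Lambda$ because $p(\pm g)=\pm\Lambda(g)$ for $g\in\mathcal V$.
By the Riesz theorem, $\ell$ is integration against a finite positive
measure $\mu$. This proves \eqref{eq:rep} for tracial pairs. Axiom (A3) has
not yet been used for $D$.

\subsection{Remove the trace and comparability}
Suppose that \eqref{eq:rep} holds for a sequence $X_k$ approximating $X$.
For each $\theta$ we have $R_\theta(X_k)\leq R_\theta(X)$ and
$R_\theta(X_k)\to R_\theta(X)$. Fatou's lemma and the first inequality give
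\[
 D(X)=\lim_kD(X_k)=\lim_k\int_KR_\theta(X_k)\,d\mu=\int_KR_\theta(X)\,d\mu,
\]
also when the value is infinite. Three applications of this observation,
following Lemma~\ref{lem:approx}, prove \eqref{eq:rep} for all pairs.

\subsection{Uniqueness and the converse}
Let $\mu$ be a finite signed measure such that $\int R(X)\,d\mu=0$ for
every faithful pair $X$ on a matrix algebra. The same then holds on all
finite-dimensional algebras, by equivalence of pairs. In this subsection
$X$ ranges over these faithful pairs. Let $Q(X)\in C(K)$ be the function
$\theta\mapsto Q_\theta(X)$, with value $1$ at the ends. Define
$q_X\in C(K)$ by
\[
 q_X=\frac{1-Q(X)}{\alpha\beta}\quad\text{for }0<\alpha<1,\qquad
 q_X=R(X)\quad\text{at the ends}.
\]

For $0<t<1$ consider $X_t=(t\varphi\oplus(1-t),\ t\psi\oplus(1-t))$ on
$M\oplus\C$. Then $Q(X_t)=1-t+tQ(X)$, and $R(X_t)=tR(X)$ at the ends. Hence
$0\leq R(X_t)/t\leq R(X)$, and $R(X_t)/t\to q_X$ pointwise as
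$t\downarrow0$. Dominated convergence gives $\int q_X\,d\mu=0$. Fix a pair
$Z$ of distinct faithful qubit states. The identity
\[
 q_{X\otimes Z}=q_X+Q(X)\,q_Z
\]
now shows that the measure $q_Z\mu$ annihilates every $Q(X)$.

The real span of the functions $Q(X)$ is a unital algebra. It separates all
points of $K$ except the two ends, for the following three reasons.
\begin{itemize}
\item $Q(Z)$ equals $1$ at the ends and is smaller elsewhere.
\item On the classical pair $((1-\varepsilon,\varepsilon),(\frac12,\frac12))$,
the value of $Q_{\alpha,z}$ tends to $2^{\alpha-1}$ as
$\varepsilon\downarrow0$. This distinguishes the values of $\alpha$.
\item On $W_{\kappa,\varepsilon}$ it tends to $\kappa^{2z}$ for finite $z$.
By monotonicity in $z$, it tends to $0$ for $z=\infty$. This distinguishes
the values of $z$.
\end{itemize}
By the Stone--Weierstrass theorem, $q_Z\mu$ is carried by the ends. So is
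$\mu$, since $q_Z>0$. Finally, $S(\varphi\rs\psi)$ and $S(\psi\rs\varphi)$
are linearly independent: on the classical pairs above, the first tends to
$\log2$ and the second to infinity. Thus $\mu=0$, which proves uniqueness.

For the converse, an integral \eqref{eq:rep} inherits (A1) and (A2) from
the $R_\theta$, and it inherits (A3) by Fatou's lemma. This completes the
proof of Theorem~\ref{thm:main}. \qed

\section{Consequences}

Let $K_+$ be $K$ with the end $\alpha=0$ removed. On $K_+$ write
$D_{\alpha,z}=\alpha R_{\alpha,z}$. This is the customary normalization
$(\alpha-1)^{-1}\log Q_{\alpha,z}$ for $\alpha<1$, and it equals $S$ for
$\alpha=1$. Let $X_0$ be the classical pair $((1,0),(\frac12,\frac12))$.
Then $R_{\alpha,z}(X_0)=(\log2)/\alpha$, which is infinite at $\alpha=0$.

\begin{corollary}[Divergences below relative entropy]
The divergences satisfying \textup{(A1)--(A3)} and $D\leq S$ are exactly
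the integrals
\[
 D=\int_{K_+}D_{\alpha,z}\,d\pi(\alpha,z)
\]
with $\pi$ a positive measure of mass at most one.

Among all divergences satisfying \textup{(A1)--(A3)} and condition
\textup{(ii)}, Araki relative entropy is the largest one with
$D(X_0)=\log2$. It is the only one that reduces to the Kullback--Leibler
entropy on finite commutative algebras.
\end{corollary}
\begin{proof}
If $D$ satisfies \eqref{eq:rep} and $D(X_0)<\infty$, then $\mu$ is carried
by $K_+$, and $\pi=\alpha^{-1}\mu$ has mass $D(X_0)/\log2$. By
\eqref{eq:bounds}, $D_{\alpha,z}\leq S$. This proves the first two
assertions.

In the third case $\pi$ is a probability measure. On a faithful classical
pair of distinct states, $D_{\alpha,z}<S$ whenever $\alpha<1$. Hence $\pi$
is carried by the end $\alpha=1$.
\end{proof}

\begin{corollary}[Continuous divergences]
Apart from the identically infinite one, the jointly norm continuous
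divergences with values in $[0,+\infty]$ that satisfy \textup{(A1)} and
\textup{(A2)} are exactly the integrals \eqref{eq:rep} for which $\mu$ is
carried by $\Omega$ and
\[
 \int_\Omega\frac z{\alpha(1-\alpha)}\,d\mu<\infty.
\]
\end{corollary}
\begin{proof}
Let $D$ be such a divergence. All pairs of equal states are equivalent and
lie below every pair. Their common value is therefore finite, and is zero
by (A2). By continuity, $D(W_{\kappa_0})<\infty$ for some $\kappa_0$. For
$\kappa\geq\kappa_0$ we have
$W_{\kappa_0}\succeq W_\kappa\succeq W_{\kappa,\varepsilon}$. The last map
applies, with probability $\varepsilon$, the reflection exchanging
$\zeta_0$ and $\zeta_1$. So (ii) holds. The condition on $\mu$ follows by
evaluating \eqref{eq:rep} at $W_{\kappa_0}$, since
$R_\theta(W_{\kappa_0})$ equals $2z\log(1/\kappa_0)/(\alpha\beta)$ on
$\Omega$ and is infinite elsewhere.

Conversely, implementing vectors show that $W_\kappa\succeq X$ whenever
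$\kappa<F(X)$. Hence $Q_{\alpha,z}(X)\geq F(X)^{2z}$. Dominated convergence
gives continuity of \eqref{eq:rep} at pairs with $F(X)>0$. If $F(X)=0$ and
$\mu\ne0$, the supports are orthogonal and $D(X)=+\infty$. Continuity there
follows from Fatou's lemma.
\end{proof}

\begin{corollary}[Extreme rays]
Every $R_\theta$, including Araki relative entropy, spans an extreme ray of
the cone of all divergences satisfying \textup{(A1)--(A3)}.
\end{corollary}
\begin{proof}
If $R_\theta=D_1+D_2$, then $D_1,D_2\leq J$, so both have representing
measures. By uniqueness, their sum is the unit mass at $\theta$.
\end{proof}

For the $\alpha$-$z$ divergences on matrix algebras, extremality is due to
Haapasalo \cite{Haapasalo}.

\begin{remark}[From matrices to arbitrary algebras]
The proof of Theorem~\ref{thm:main} applies unchanged to a divergence
defined only on finite-dimensional algebras. Thus every such divergence
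satisfying (A1)--(A3) and (ii) has exactly one extension to all von Neumann
algebras satisfying (A1)--(A3). Indeed, (ii) concerns $M_2$ alone, so every
such extension has the form \eqref{eq:rep}, with the same measure.
\end{remark}

\begin{thebibliography}{99}
\bibitem{Araki} H. Araki, Relative entropy of states of von Neumann
algebras I, II, \emph{Publ. RIMS} 11 (1976), 809--833; 13 (1977), 173--192.
\bibitem{AD} K. M. R. Audenaert and N. Datta, $\alpha$-$z$-R\'enyi relative
entropies, \emph{J. Math. Phys.} 56 (2015), 022202.
\bibitem{CJW} A. Chefles, R. Jozsa and A. Winter, On the existence of
physical transformations between sets of quantum states,
\emph{Int. J. Quantum Inf.} 2 (2004), 11--21.
\bibitem{FGR} O. Fawzi, L. Gao and M. Rahaman, Asymptotic equipartition
theorems in von Neumann algebras, arXiv:2212.14700.
\bibitem{Gour} G. Gour, A single physical principle determines quantum
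relative entropy, arXiv:2607.01712.
\bibitem{HJX} U. Haagerup, M. Junge and Q. Xu, A reduction method for
noncommutative $L_p$-spaces and applications,
\emph{Trans. Amer. Math. Soc.} 362 (2010), 2125--2165.
\bibitem{Haapasalo} E. Haapasalo, Barycentric decompositions for extensive
monotone divergences, arXiv:2509.18725.
\bibitem{HJ} F. Hiai and A. Jen\v cov\'a, $\alpha$-$z$-R\'enyi divergences
in von Neumann algebras: data processing inequality, reversibility, and
monotonicity properties in $\alpha,z$, arXiv:2404.07617.
\bibitem{JOPP} V. Jak\v si\'c, Y. Ogata, Y. Pautrat and C.-A. Pillet,
Entropic fluctuations in quantum statistical mechanics. An introduction, in
\emph{Quantum Theory from Small to Large Scales}, Oxford University Press,
2012.
\bibitem{Kato} S. Kato, On $\alpha$-$z$-R\'enyi divergence in the von
Neumann algebra setting, arXiv:2311.01748.
\bibitem{KU} S. Kato and Y. Ueda, A remark on non-commutative $L^p$-spaces,
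arXiv:2307.01790.
\bibitem{Longo} R. Longo, Axioms for relative entropy, arXiv:2611.21549.
\bibitem{Matsumoto} K. Matsumoto, Reverse test and characterization of
quantum relative entropy, arXiv:1010.1030.
\bibitem{Mosonyi} M. Mosonyi, Regularized barycentric R\'enyi divergences,
arXiv:2609.17517.
\bibitem{MBV} M. Mosonyi, G. Bunth and P. Vrana, Geometric relative
entropies and barycentric R\'enyi divergences, arXiv:2207.14282.
\bibitem{MPST} X. Mu, L. Pomatto, P. Strack and O. Tamuz, From Blackwell
dominance in large samples to R\'enyi divergences and back again,
\emph{Econometrica} 89 (2021), 475--506.
\bibitem{Ogata} Y. Ogata, Approximating macroscopic observables in quantum
spin systems with commuting matrices, \emph{J. Funct. Anal.} 264 (2013),
2005--2033.
\bibitem{OP} M. Ohya and D. Petz, \emph{Quantum Entropy and Its Use},
Springer, 1993.
\bibitem{VTH} F. Verhagen, M. Tomamichel and E. Haapasalo, Conditions for
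large-sample majorization of pairs of flat states in terms of $\alpha$-$z$
relative entropies, arXiv:2507.07520.
\bibitem{WGE} H. Wilming, R. Gallego and J. Eisert, Axiomatic
characterization of the quantum relative entropy and free energy,
\emph{Entropy} 19 (2017), 241.
\bibitem{Zhang} H. Zhang, From Wigner--Yanase--Dyson conjecture to
Carlen--Frank--Lieb conjecture, \emph{Adv. Math.} 365 (2020), 107053.
\end{thebibliography}

\end{document}
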